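\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\zo}{\{0,1\}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\coAM}{\mathsf{coAM}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\SBP}{\mathsf{SBP}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Side}{\textsc{Side}}
\newcommand{\Gap}{\textsc{GapSide}}

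\title{Discrepancy Does Not Bound Arthur--Merlin Communication,\\ Even for Total Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We construct a total $n$-bit communication problem that has discrepancy
$2^{-\Omega(n^{1/8})}$, although both it and its complement have Arthur--Merlin
protocols of cost $O(\log n)$. Thus $\AM\cap\coAM\not\subseteq\PP$, and in
particular $\MA\neq\AM$, for \emph{total} functions. Earlier separations
(Klauck, {\footnotesize CCC 2011}) needed a promise. We remove the promise using a
polynomial identity test, applied to a certificate that is easy to check but hard
to read. The same construction gives a total function in $\SBP\setminus\MA$, and a
total function in $\MA\cap\mathsf{coMA}$ that is hard for quantum protocols.
\end{abstract}

\section{Introduction}

This paper shows that Arthur--Merlin communication keeps its power when promises
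are forbidden. In an Arthur--Merlin protocol, Alice and Bob toss public coins and
then receive a short proof from an untrusted prover. Formally, $\AM(F)$ is the
least $c$ such that some random union of at most $2^c$ rectangles contains each
1-input of $F$ with probability at least $2/3$, and each 0-input with probability
at most $1/3$. Proving strong lower bounds on $\AM(F)$ for an explicit $F$ is a
long-standing challenge \cite{BFS86,GPW18}.

The situation is different if the proof comes before the coins. Write $\MA(F)$ for
the least $c$ such that there are $2^c$ public-coin protocols, of $c$ bits each,
where every 1-input is accepted by at least one of them with probability at least
$2/3$, and every 0-input is accepted by each of them with probability at most
$1/3$. Then $\MA(F)=\Omega(\sqrt{\log(1/\disc(F))})$, where
\[
 \disc(F):=\min_\mu\ \max_{\text{rectangle }R}\
 \big|\mu(R\cap F^{-1}(1))-\mu(R\cap F^{-1}(0))\big|
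\]
is the \emph{discrepancy}. One might hope for a similar bound on $\AM(F)$, at least
for total $F$, because totality often makes proofs much less useful. Three examples
illustrate the role of a promise.

\begin{example}[Which Side]
Alice and Bob hold two instances of \textsc{Set Intersection}, exactly one of which
is intersecting, and must say which one. Both answers have certificates of
$O(\log n)$ bits, yet the problem is hard for randomized protocols \cite{Kla03}. A
total function with such certificates has a deterministic protocol of cost
$O(\log^2 n)$ \cite{AUY83}.
\end{example}

\begin{example}[Decision Trees]
Suppose a total boolean function and its negation both have Arthur--Merlin decision
trees of depth $c$. Then its block sensitivity is $O(c)$, so it has a deterministic
decision tree of depth $O(c^3)$ \cite{BBC01}. In this model, $\AM\cap\coAM$
collapses to $\mathsf P$ for total functions.
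\end{example}

\begin{example}[Gap Majority]
Alice and Bob hold many instances of \textsc{Set Intersection}, and either most are
intersecting or few are. The coins select an instance, and Merlin names a common
element. Problems of this kind have $\AM$ cost $O(\log n)$ and discrepancy
$2^{-n^{\Omega(1)}}$ \cite{Ver95,Kla11}. The protocol breaks down when about half of
the instances intersect.
\end{example}

Does small discrepancy imply large $\AM$ cost for \emph{total} functions? If so,
\textsc{Inner Product} would be an explicit hard function for $\AM$. The answer is no.

\begin{theorem}\label{thm:main}
There is a total function $F\colon\zo^n\times\zo^n\to\zo$, computable in polynomial
time, with
\[
 \AM(F),\ \AM(\neg F)=O(\log n)
 \qquad\text{and}\qquad
 \disc(F)\le 2^{-\Omega(n^{1/8})}.
\]
\end{theorem}

The class $\PP$ consists of the problems with $\log(1/\disc)\le\mathrm{polylog}\,n$
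\cite{Kla07}, so the theorem says that $\AM\cap\coAM\not\subseteq\PP$ for total
functions. The bound $O(\log n)$ cannot be lowered to $o(\log n)$, since an
$\AM$ protocol of cost $c$ gives a randomized protocol of cost $2^c+1$.

\paragraph{Separation of $\AM$ and $\MA$.}
Klauck \cite{Kla11}, building on Vereshchagin \cite{Ver95}, gave a \emph{partial}
function with $\AM$ cost $O(\log n)$ and $\PP$ cost $\Omega(n^{1/3})$. Bouland, Chen,
Holden, Thaler, and Vasudevan \cite{BCH17} strengthened the separation from
discrepancy to sign-rank, again for a partial function. To our knowledge, no total
function was known to lie in $\AM\setminus\MA$, let alone in $\AM\setminus\PP$.
Theorem~\ref{thm:main} gives one, and it remains hard even when Merlin's proof and
the protocol are quantum ($\QMA$):

\begin{corollary}\label{cor:ma}
There is a total $F$ with $\AM(F)=O(\log n)$ and $\MA(F),\QMA(F)=\Omega(n^{1/16})$.
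\end{corollary}

We have not optimized the exponents, and we do not obtain a sign-rank lower bound.

\paragraph{Removing promises.}
Several other separations have recently been made total. Wang and Wu \cite{WW26}
proved $\mathsf{BPP}\not\subseteq\mathsf{P}^{\mathsf{NP}}$, and Gavinsky \cite{Gav26}
obtained an exponential quantum advantage. Le Gall \cite{LG26} refined the latter
into a general conversion for quantum-versus-randomized separations, combining
lookup functions \cite{ABB16} with fully linear PCPs \cite{BBC19}. In a lookup
function, the answers to several promise problems form an address, and the cell at
that address certifies those answers. This cannot prove Theorem~\ref{thm:main}: if
addresses are short and cells are cheap to check, Merlin can name the cell, and the
function lies in $\MA\subseteq\PP$. We need a certificate that sits in plain view and
proves that the promise holds, \emph{without giving away the answer}.

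\subsection*{One Encoding with Three Corollaries}

Such a certificate exists for every promise that has a small circuit. Below, the size
of a circuit counts its inputs as well as its gates.

\begin{theorem}\label{thm:encoding}
Let $L\subseteq\zo^N$ be accepted by a (possibly non-deterministic) circuit of size
$s$, and let $2\le t\le s$. For some $n$ with $s\le n=O(t^2s^2\log s)$, there are a
set $\cV\subseteq\zo^n\times\zo^n$ of \emph{valid} inputs, a map
$\dec\colon\cV\to L$, and distributions $\mu_x$ on $\dec^{-1}(x)$ for $x\in L$, such
that:
\begin{enumerate}
\item[(a)] A public-coin protocol of cost $O(\log s)$ always accepts valid inputs,
and accepts each invalid input with probability at most $1/(100N)$.
\item[(b)] For each $j\in[N]$, a deterministic protocol of cost $O(\log s)$ outputs
the $j$-th bit of $\dec$ on every valid input.
\item[(c)] For every rectangle $R$ there is a real polynomial $p$ of degree at most
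$4t$, with $|p|\le1$ on $\zo^N$, such that $|\mu_x(R)-p(x)|\le t^{-t}$ for all $x\in L$.
\end{enumerate}
\end{theorem}

Any promise problem $g\colon L\to\zo$ now defines a total function
\[
 g^\sharp(\alpha,\beta):=\begin{cases}
 g(\dec(\alpha,\beta))&\text{if }(\alpha,\beta)\in\cV,\\
 0&\text{otherwise.}\end{cases}
\]
By (a) and (b), query algorithms for $g$ become protocols for $g^\sharp$. By (c),
polynomial-method lower bounds for $g$ become communication lower bounds. Besides
Corollary~\ref{cor:ma}, this gives:
\begin{itemize}
\item A total function in $\SBP\setminus\MA$ (Corollary~\ref{cor:sbp}). The
separation of \cite{GLM16} uses a partial function.
\item A total function in $\MA\cap\mathsf{coMA}$ with quantum communication cost
$\Omega(n^{1/6})$ (Corollary~\ref{cor:quantum}). So the theorem of \cite{AUY83} fails
for Merlin--Arthur proofs, even if the simulating protocol may be quantum.
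\end{itemize}

Our proof has parallels with the analysis by G\"o\"os, Harms, and Riazanov \cite{GHR25} of
the \textsc{RankOne} problem, a special case of the rank problems of \cite{SS24}. That analysis
rests on two facts. A small random linear sketch decides whether a shared matrix has
rank at most one, with no promise on the input; and a count of four-cycles shows that
this property is nevertheless far from simple. We use a polynomial identity test, which can be written as a rank-one test, to check the
certificate, and a four-cycle count like theirs to hide it.

\paragraph{Analytic step: a rank-one mask.}
The certificate is a pair of polynomials, shared as $AB+U+V$, where Alice has $A,U$
and Bob has $B,V$. The coefficients of $AB$ are the anti-diagonal sums of a rank-one
matrix. Counting four-cycles shows that a rectangle sees essentially only the linear
functionals of low rank. The mask is the point--line incidence form studied in
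\cite{GH26}, and the additive shares play the same role as in the pattern matrix
method \cite{She11} and in \cite{GIM16}.

\paragraph{Algebraic step: wires at points of high degree.}
A functional of low rank only reads a residue modulo a polynomial of low degree. We
store the input bits at points of the base field, and all other wires of the circuit
at points of high degree over it, where such residues cannot reach them. Checking a
circuit by polynomial division, and masking with a random multiple of the divisor,
are standard tools from zero-knowledge proofs \cite{GGPR13,BCGV16}. Hiding a proof
from a verifier with few queries is the idea behind zero-knowledge PCPs \cite{KPT97}.

\section{The Problem}\label{sec:problem}

We begin with the promise problem, which follows \cite{Ver95,Kla11,BCH17}. The
function $\Side_m$ is defined on pairs $(y,y')\in\zo^m\times\zo^m$ in which exactly
one string is nonzero. It equals $1$ if $y\ne0$, and $0$ if $y'\neq0$. An input of
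$\Gap_{k,m}$ consists of $k$ such pairs, called \emph{rows}. Its value is $b$ if at
least $3k/4$ rows have $\Side_m=b$, and it is undefined if this holds for neither
$b\in\zo$. The domain has a circuit of size $O(km)$. The function in
Theorem~\ref{thm:main} will be $\Gap_{k,m}^\sharp$.

We now define the encoding for general $L,s,t$.

\paragraph{Equations.}
After enlarging $s$ by a constant factor, we may describe $L$ by $s$ equations
\begin{equation}\label{eq:system}
 z_{a(i)}\,z_{b(i)}+z_{c(i)}=\kappa_i,\qquad i\in[s],\quad\kappa_i\in\zo,
\end{equation}
in variables $z_1,\dots,z_r$, where $N\le r\le s$. This means that, over any field of
characteristic 2, all solutions are 0/1-valued and their projections to
$(z_1,\dots,z_N)$ form exactly $L$. To obtain the system, take a variable for each
wire and include $z_jz_j+z_j=0$ for every variable. Write each \textsc{Nand} gate as
$z_az_b+z_c=1$. Force the output wire $z_o$ to be $1$ by the equation
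$z_oz_d+z_o=1$, with a fresh variable $z_d$. Repeat equations if needed to reach $s$.

\paragraph{Points.}
Let $e$ be the least odd integer greater than $t$, and let $D:=10e^2s^2$. Let $q$ be
the least power of two with $q\ge400Des^2$. Then $q\ge t^4$ and $\log q=O(\log s)$.
Put $\bF:=\bF_q$, let $\bK=\bF(\zeta)$ be an extension of degree $e$, and fix distinct
$\theta_1,\dots,\theta_s\in\bF$. Each $\zeta_i:=\zeta+\theta_i$ generates $\bK$. Since
$e$ is odd, the traces
$\mathrm{Tr}_{\bK/\bF}(\zeta_i)=\mathrm{Tr}_{\bK/\bF}(\zeta)+\theta_i$ are distinct, so
the $\zeta_i$ have distinct minimal polynomials. Equation $i$ is placed at $\zeta_i$,
and variable $j$ is placed at
\[
 \pi_j:=\begin{cases}\theta_j&\text{if }j\le N,\\ \zeta_j&\text{if }N<j\le r.\end{cases}
\]
Let $Z\in\bF[X]$ be the product of the minimal polynomials of $\zeta_1,\dots,\zeta_s$.
By the Chinese remainder theorem, evaluation at these points is an isomorphism
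$\bF[X]/(Z)\cong\bK^s$. Hence there are $\phi_1,\phi_2,\phi_3,\kappa\in\bF[X]$ of
degree less than $es$ with
\[
 \phi_1(\zeta_i)=\pi_{a(i)},\quad\phi_2(\zeta_i)=\pi_{b(i)},\quad
 \phi_3(\zeta_i)=\pi_{c(i)},\quad\kappa(\zeta_i)=\kappa_i\qquad(i\in[s]).
\]
For $W\in\bF[X]$, define $\Phi(W):=(W\circ\phi_1)(W\circ\phi_2)+W\circ\phi_3+\kappa$.
Evaluating at each $\zeta_i$ shows that
\begin{equation}\label{eq:divides}
 Z\text{ divides }\Phi(W)
 \iff (W(\pi_1),\dots,W(\pi_r))\text{ solves \eqref{eq:system}.}
\end{equation}

\paragraph{Inputs.}
Write $\cP_d$ for the space of polynomials over $\bF$ of degree at most $d$, and
$\cP_d^2$ for the space of pairs of them. Alice receives $A\in\cP_D^2$ and
$U\in\cP_{2D}^2$. Bob receives $B\in\cP_D^2$ and $V\in\cP_{2D}^2$. Each player has
$n=2(3D+2)\log q=O(t^2s^2\log s)$ bits. Multiplying pairs componentwise, set
\[
 (W,Q):=AB+U+V\in\cP_{2D}^2 .
\]
The input is \emph{valid} if the matrix
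\begin{equation}\label{eq:matrix}
 \begin{pmatrix}
 W\circ\phi_1& ZQ+W\circ\phi_3+\kappa\\ 1& W\circ\phi_2
 \end{pmatrix}
\end{equation}
has rank one over $\bF(X)$, or equivalently, if $\Phi(W)=ZQ$. For a valid input put
$\dec:=(W(\theta_1),\dots,W(\theta_N))$. This lies in $L$ by \eqref{eq:divides}.

The fields can be constructed in deterministic polynomial time \cite{Sho90}, and the
rest is linear algebra. So, given the circuit, validity and $\dec$ are computable in
time polynomial in $n$.

\begin{proposition}\label{prop:upper}
Properties (a) and (b) of Theorem~\ref{thm:encoding} hold.
\end{proposition}
\begin{proof}
For any public $\theta\in\bF$, Bob can compute $W(\theta)$ and $Q(\theta)$ once Alice
sends $A(\theta)$ and $U(\theta)$. This takes $4\log q$ bits. Taking
$\theta=\theta_j$ proves (b).

For (a), the players choose a uniformly random $\theta\in\bF$. They evaluate $W$ at
$\phi_1(\theta),\phi_2(\theta),\phi_3(\theta)$ and $Q$ at $\theta$, and accept if the
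matrix \eqref{eq:matrix} has rank one at $X=\theta$. A valid input always passes. For
an invalid input, the determinant is a nonzero polynomial of degree at most $4Des$.
It vanishes at $\theta$ with probability at most $4Des/q\le1/(100s)\le 1/(100N)$.
\end{proof}

The upper bound in Theorem~\ref{thm:main} follows at once.

\begin{proposition}\label{prop:am}
For $F=\Gap_{k,m}^\sharp$ we have $\AM(F),\AM(\neg F)=O(\log n)$.
\end{proposition}
\begin{proof}
The public coins select a row $(y,y')$ and the randomness for the test in (a).

For $F$, Merlin names a position in $y$. The players accept if the test passes and
the protocol in (b) reports a $1$ at that position. A 1-input is accepted with
probability at least $3/4$. A valid 0-input is accepted with probability at most
$1/4$, and an invalid input with probability at most $1/100$.

For $\neg F$, Merlin names a position in $y'$. The players accept if the test fails
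or a $1$ is reported at that position. An invalid input is accepted with probability
at least $99/100$, a valid 0-input of $F$ with probability at least $3/4$, and a
1-input of $F$ with probability at most $1/4$.

In both cases, once the coins are fixed, the accepted inputs form a union of
$m\cdot2^{O(\log s)}=n^{O(1)}$ rectangles.
\end{proof}

\section{Analytic Step}

Let $\psi\colon\bF\to\{\pm1\}$ be a nontrivial additive character. The characters of
$\cP_{2D}^2$ are the functions $\chi_\lambda:=\psi\circ\lambda$, where
$\lambda\colon\cP_{2D}^2\to\bF$ is $\bF$-linear. Define $\rk(\lambda)$ to be the rank
of the bilinear form $(A,B)\mapsto\lambda(AB)$ on $\cP_D^2\times\cP_D^2$. For example,
evaluating one of the two polynomials at a point of $\bF$ has rank one.

For $P\in\cP_{2D}^2$, let $\rho_P$ be the distribution on inputs in which $A,B,U$ are
independent and uniform, and $V:=P+AB+U$. Under $\rho_P$ we always have $(W,Q)=P$.

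\begin{lemma}\label{lem:analytic}
For every rectangle $R$ there are real numbers $c_\lambda$ such that
\[
 \rho_P(R)=\sum_\lambda c_\lambda\,\chi_\lambda(P)\quad\text{for all }P,
 \qquad\text{and}\qquad
 \sum_\lambda|c_\lambda|\,q^{\rk(\lambda)/4}\le1 .
\]
\end{lemma}
\begin{proof}
Write the indicator of $R$ as $f(A,U)\,h(B,V)$, with $f,h$ boolean. Expand both in
their second argument:
\[
 f(A,U)=\sum_\lambda f_\lambda(A)\chi_\lambda(U),\qquad
 h(B,V)=\sum_\lambda h_\lambda(B)\chi_\lambda(V).
\]
Substituting $V=P+AB+U$ and averaging over $U$ leaves only the diagonal terms. This
gives the claimed expansion of $\rho_P(R)$, with
\[
 c_\lambda=\E_{A,B}\big[f_\lambda(A)\,h_\lambda(B)\,\chi_\lambda(AB)\big].
\]
Let $H$ be the $T\times T$ sign matrix $H(A,B):=\chi_\lambda(AB)$, where
$T=|\cP_D^2|$. Its four-cycle count is
\[
 \frac{\tr((H^{\top}H)^2)}{T^4}
 =\E_{A,A',B,B'}\chi_\lambda\big((A+A')(B+B')\big)
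 =\Pr_A\big[\lambda(AB)=0\text{ for all }B\big]=q^{-\rk(\lambda)} .
\]
So the spectral norm of $H$ is at most $Tq^{-\rk(\lambda)/4}$. With
$\|f_\lambda\|^2:=\E_Af_\lambda(A)^2$, and likewise for $h_\lambda$, we get
$|c_\lambda|\le q^{-\rk(\lambda)/4}\|f_\lambda\|\,\|h_\lambda\|$. By Cauchy--Schwarz
and Parseval,
\[
 \sum_\lambda\|f_\lambda\|\,\|h_\lambda\|
 \le\Big(\sum_\lambda\|f_\lambda\|^2\Big)^{1/2}\Big(\sum_\lambda\|h_\lambda\|^2\Big)^{1/2}
 =\big(\E f^2\cdot\E h^2\big)^{1/2}\le1.\qedhere
\]
\end{proof}

\section{Algebraic Step}

We first define $\mu_x$. Let $Y\in\bF[X]$ be the product of the minimal polynomials
of $\pi_1,\dots,\pi_r$. It is squarefree, and $\deg Y\le es$. For each $x\in L$, fix a
solution $z$ of \eqref{eq:system} extending $x$. By the Chinese remainder theorem,
there is $W_x\in\bF[X]$ of degree less than $\deg Y$ with $W_x(\pi_j)=z_j$ for all $j$.
Choose $S\in\cP_{4t-1}$ uniformly at random, and set
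\begin{equation}\label{eq:honest}
 W:=W_x+YS,\qquad Q:=\Phi(W)/Z .
\end{equation}
By \eqref{eq:divides}, $Q$ is a polynomial. Since $\deg W<es+4t\le5es$, we have
$\deg\Phi(W)\le10e^2s^2=D$. Thus $W$ and $Q$ both lie in $\cP_D$, and not merely in
$\cP_{2D}$. To sample from $\mu_x$, draw $(W,Q)$ as in \eqref{eq:honest} and then draw
an input from $\rho_{(W,Q)}$. This input is always valid and decodes to $x$.

The next two lemmas show that a character of low rank learns almost nothing about $x$.

\begin{lemma}\label{lem:residue}
If $\rk(\lambda)\le t$, then there is a nonzero $u\in\cP_t$ such that, for
$W,Q\in\cP_D$, the value $\lambda(W,Q)$ is determined by $(W\bmod u,\ Q\bmod u)$.
\end{lemma}
\begin{proof}
Write $\lambda(W,Q)=\lambda_1(W)+\lambda_2(Q)$. Let $r_i$ be the rank of the form
$(A,B)\mapsto\lambda_i(AB)$ on $\cP_D\times\cP_D$, so that
$r_1+r_2=\rk(\lambda)\le t\le D$. The space $\cP_{r_i}\subseteq\cP_D$ has dimension
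$r_i+1$, so it contains a nonzero $v_i$ with $\lambda_i(v_iB)=0$ for all $B\in\cP_D$.
Dividing a polynomial in $\cP_D$ by $v_i$ leaves a quotient in $\cP_D$. Hence on
$\cP_D$, the value of $\lambda_i$ depends only on the remainder modulo $v_i$. Take
$u:=v_1v_2$.
\end{proof}

\begin{lemma}\label{lem:hiding}
For every nonzero $u\in\cP_t$ there is a set $J\subseteq[N]$ with $|J|\le4t$ such
that, for $x\in L$ and $(W,Q)$ drawn as in \eqref{eq:honest}, the distribution of
$(W\bmod u,\ Q\bmod u)$ depends only on $x_J$.
\end{lemma}
\begin{proof}
We may assume $\deg u\geq 1$. Put $\phi_0:=X$. For $i=0,1,2,3$, let $u_i$ be the
minimal polynomial over $\bF$ of the element $\phi_i$ of the algebra $\bF[X]/(u)$.
Then $\deg u_i\le t$ and $u_i\circ\phi_i\equiv0\pmod u$. Let $\bar u:=u_0u_1u_2u_3$.

\begin{description}
\item[The residue $W\bmod\bar u$ determines the pair.]
Since $u_i\circ\phi_i\equiv 0\pmod u$, the residue $W\bmod u_i$ determines
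$(W\circ\phi_i)\bmod u$. So $W\bmod\bar u$ determines both $W\bmod u$ and
$\Phi(W)\bmod u$. Every irreducible factor of $Z$ has degree $e>t$, so $Z$ is
invertible modulo $u$. Therefore $Q\bmod u$ is determined too.

\item[The distribution of $W\bmod\bar u$ depends only on $x_J$.]
Let $J:=\{j\le N:\bar u(\theta_j)=0\}$, so $|J|\le\deg\bar u\le4t$. The irreducible
factors of $\bar u$ have degree at most $t$. Those of $Y$ are the $X-\theta_j$ with
$j\le N$, together with polynomials of degree $e>t$. As $Y$ is squarefree,
\[
 G:=\gcd(Y,\bar u)=\prod_{j\in J}(X-\theta_j).
\]
Since $\deg\bar u\le4t$, the residue $S\bmod\bar u$ is uniform. So $YS\bmod\bar u$ is
uniform on the ideal generated by $G$ in $\bF[X]/(\bar u)$. It follows that
$W\bmod\bar u$ is uniform on the residues congruent to $W_x$ modulo $G$. These are
exactly the residues that take the value $x_j$ at $\theta_j$ for every $j\in J$.
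\qedhere
\end{description}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:encoding}]
By Proposition~\ref{prop:upper}, only (c) remains. For $x\in L$, let
$p_\lambda(x):=\E\chi_\lambda(W,Q)\in[-1,1]$, with $(W,Q)$ drawn as in
\eqref{eq:honest}. By Lemma~\ref{lem:analytic},
\[
 \mu_x(R)=\sum_\lambda c_\lambda\,p_\lambda(x).
\]
Suppose $\rk(\lambda)\le t$. By Lemmas~\ref{lem:residue} and~\ref{lem:hiding},
$p_\lambda(x)$ depends only on $x_J$, for some $J$ of size at most $4t$. Extend
$p_\lambda$ to $\zo^N$ as a function of $x_J$, giving the value $0$ to patterns that
do not occur in $L$. The extension has degree at most $4t$ and takes values in
$[-1,1]$. Now set
\[
 p:=\sum_{\rk(\lambda)\le t}c_\lambda\,p_\lambda .
\]
Then $\deg p\le4t$ and $|p|\le\sum_\lambda|c_\lambda|\le1$ on $\zo^N$. For $x\in L$,
\[
 |\mu_x(R)-p(x)|\le\sum_{\rk(\lambda)>t}|c_\lambda|\le q^{-t/4}\le t^{-t}.\qedhere
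\]
\end{proof}

\section{Discrepancy Bound}

It remains to find input distributions for $\Gap$ that polynomials of low degree
cannot tell apart. We use a version of the dual polynomial for \textsc{Or}
\cite{Spa08}. A proof is included in Appendix~\ref{app}.

\begin{lemma}\label{lem:interpolation}
Let $d\geq1$, $\omega_0:=1$, and $\omega_j:=25j^2$ for $j\in[d]$. There are real
numbers $\sigma_0,\dots,\sigma_d$ such that $f(0)=\sum_j\sigma_jf(\omega_j)$ for every
univariate polynomial $f$ of degree at most $d$. Moreover, the negative ones sum to
$-\delta$ with $\delta\le1/6$, and $\sum_j|\sigma_j|=1+2\delta\le4/3$.
\end{lemma}

\begin{lemma}\label{lem:side}
Let $m=25d^2$. There are distributions $\nu_0,\nu_1$ on the domain of $\Side_m$ such
that $\Pr_{\nu_b}[\Side_m=b]\ge7/8$ for $b\in\zo$, and $\E_{\nu_0}p=\E_{\nu_1}p$ for
every polynomial $p$ of degree at most $d$.
\end{lemma}
\begin{proof}
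Choose $j$ with probability $|\sigma_j|/(1+2\delta)$, and let $y_j\in\zo^m$ be
uniform among strings of weight $\omega_j$. The distribution $\nu_1$ outputs $(y_j,0)$
if $\sigma_j>0$, and $(0,y_j)$ otherwise. The distribution $\nu_0$ does the opposite.
Then $\Pr_{\nu_b}[\Side_m=b]=(1+\delta)/(1+2\delta)\ge7/8$.

By symmetrization \cite{MP69}, the average of $p(y,0)-p(0,y)$ over strings $y$ of
weight $\omega$ equals $f(\omega)$ for a polynomial $f$ of degree at most $d$. Clearly
$f(0)=0$. Hence
$(1+2\delta)(\E_{\nu_1}p-\E_{\nu_0}p)=\sum_j\sigma_jf(\omega_j)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t\ge2$, set $d:=4t$, $m:=25d^2$, and $k:=32t\lceil\log_2t\rceil$. Let
$F:=\Gap_{k,m}^\sharp$. Here $s=O(t^3\log t)$, so $n=O(t^8\log^3t)$. Other input
lengths are handled by padding. The upper bounds are Proposition~\ref{prop:am}.

A monomial of degree at most $d$ is a product of monomials of degree at most $d$ in
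the individual rows. So the product distributions $\nu_0^k$ and $\nu_1^k$ give the
same expectation to every polynomial of degree at most $d$. By Hoeffding's inequality,
a sample from $\nu_b^k$ is a $b$-input of $\Gap_{k,m}$ except with probability
$\exp(-k/32)\le t^{-t}$. Let $\tilde\nu_b$ be $\nu_b^k$ conditioned on this event. Let
$\bar\mu_b:=\E_{x\sim\tilde\nu_b}\mu_x$, which is supported on $F^{-1}(b)$.

Fix a rectangle $R$, and take $p$ from Theorem~\ref{thm:encoding}(c). Since
$|p|\le1$ on the whole cube, conditioning changes its expectation by at most
$2t^{-t}$. Thus $|\bar\mu_b(R)-\E_{\nu_b^k}p|\le3t^{-t}$ for both values of $b$, and so
\begin{equation}\label{eq:close}
 |\bar\mu_1(R)-\bar\mu_0(R)|\le6t^{-t}.
\end{equation}
The distribution $(\bar\mu_0+\bar\mu_1)/2$ shows that $\disc(F)\le3t^{-t}$. Finally,
$t\log t=\Omega(n^{1/8})$.
\end{proof}

\section{Consequences}

Say that a real matrix $M$ has \emph{weight at most $K$} if it is a linear combination
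of rectangles whose coefficients have absolute values summing to at most $K$. By
linearity, Theorem~\ref{thm:encoding}(c) gives for each such $M$ a polynomial $p$ with
\begin{equation}\label{eq:weight}
 \deg p\le4t,\qquad|p|\le K\text{ on }\zo^N,\qquad
 \big|\E\nolimits_{\mu_x}M-p(x)\big|\le Kt^{-t}\text{ for }x\in L.
\end{equation}

\subsection{Arthur--Merlin vs.\ Merlin--Arthur}

We use the following standard observation.

\begin{lemma}\label{lem:ma}
If $\MA(F)\le c$ with $c\geq 1$, then there is a non-negative matrix $M$ of weight
$2^{O(c^2)}$ with $M\ge0.99$ on $F^{-1}(1)$ and $M\le0.01$ on $F^{-1}(0)$.
\end{lemma}
\begin{proof}
Replace each of the $2^c$ protocols by the majority of $O(c)$ runs, so that the error
drops to $2^{-c}/100$. Let $M$ be the sum of their acceptance probabilities. Each
summand is an average of unions of $2^{O(c^2)}$ disjoint rectangles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ma}]
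Take $F$ from Theorem~\ref{thm:main}, and let $c=\MA(F)$. Lemma~\ref{lem:ma} and
\eqref{eq:close} give $0.98\le2^{O(c^2)}\cdot6t^{-t}$, so $c=\Omega(n^{1/16})$. The
quantum bound follows from the inequality
$\QMA(F)=\Omega(\sqrt{\log(1/\disc(F))})$ of \cite{Kla11}.
\end{proof}

\subsection{Approximate Counting vs.\ Merlin--Arthur}

The class $\SBP$ lies between $\MA$ and $\AM$. Here $\SBP(F)$ is the least value of
$c+\log(1/\epsilon)$ over all $c$-bit public-coin protocols that accept 1-inputs with
probability at least $\epsilon$ and 0-inputs with probability at most $\epsilon/2$.

\begin{corollary}\label{cor:sbp}
There is a total $F$ with $\SBP(F)=O(\log n)$ and $\MA(F)=\Omega(n^{1/16})$.
\end{corollary}

The proof restricts a polynomial to a hyperbola, an idea due to Aaronson, Kothari,
Kretschmer, and Thaler \cite{AKKT20}.

\begin{proof}
Set $d:=4t$, $w:=\lceil Ct\log t\rceil$ for a large constant $C$, and $m:=331wd^2$.
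For $y\in\zo^m$, let $g(y)=0$ if $|y|\le w$ and $g(y)=1$ if $|y|\ge2w$. Let $L$ be the
set of pairs $(y,y')$ on which $g$ is defined for both strings. Apply
Theorem~\ref{thm:encoding} to $L$, which gives $n=O(t^8\log^3t)$. Let $F_1$ and $F_2$
be the total functions obtained from $(y,y')\mapsto g(y)$ and $(y,y')\mapsto g(y')$.
Let $F$ equal $F_1$ or $F_2$ according to one extra bit of Alice's input.

For the upper bound, Alice announces this bit. The players run the validity test and
read a uniformly random position of the selected string. They accept if the test
passes and the position holds a $1$. This is an $\SBP$ protocol with $\epsilon=2w/m$,
because invalid inputs pass the test with probability less than $w/m$.

For the lower bound, let $c=\MA(F)$, so that $\MA(F_1\wedge F_2)=O(c)$. Apply
Lemma~\ref{lem:ma} and \eqref{eq:weight} to $F_1\wedge F_2$ to get a multilinear
polynomial $p(y,y')$, with $1\leq K=2^{O(c^2)}$. Let $P(\xi,\xi')$ be the expectation
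of $p$ when all bits are independent, with mean $\xi/m$ in $y$ and mean $\xi'/m$ in
$y'$. Then $\frac12(P(\xi,\xi')+P(\xi',\xi))$ is a symmetric polynomial of degree at
most $d$, and so it is a polynomial in $\xi+\xi'$ and $\xi\xi'$. Substituting
\[
 \xi\xi'=9w^2,\qquad\xi+\xi'=6w+13w\omega
\]
turns it into a polynomial $f(\omega)$ of degree at most $d$.

At $\omega=0$ we have $\xi=\xi'=3w$. By the Chernoff bound, $g(y)=g(y')=1$ except with
probability $t^{-t}$. Hence $f(0)\ge0.99-3Kt^{-t}$.

At $\omega=\omega_j$ we have $19w\le\xi+\xi'\le m$. The smaller of $\xi,\xi'$ is at
most $3w$, so the larger is at least $16w$, and therefore the smaller is in fact at
most $9w/16$. By the Chernoff bound, except with probability $t^{-t}$, one of
$g(y),g(y')$ is $0$ and the other is $1$. Hence $|f(\omega_j)|\le0.01+2Kt^{-t}$.

Lemma~\ref{lem:interpolation} now gives
$0.99-3Kt^{-t}\le\frac43(0.01+2Kt^{-t})$. So $K=\Omega(t^t)$, and
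$c=\Omega(\sqrt{t\log t})=\Omega(n^{1/16})$.
\end{proof}

\subsection{Two-Sided Proofs vs.\ Quantum Communication}

Write $\mathsf Q^*(F)$ for the bounded-error quantum communication cost with unlimited
shared entanglement. The matrix of acceptance probabilities of such a protocol with
$c$ qubits has $\gamma_2$-norm $2^{O(c)}$. By Grothendieck's inequality it therefore
has weight $2^{O(c)}$ \cite{LS09}.

\begin{corollary}\label{cor:quantum}
There is a total $F$ with $\MA(F),\MA(\neg F)=O(\log n)$ and
$\mathsf Q^*(F)=\Omega(n^{1/6})$.
\end{corollary}
\begin{proof}
Let $F:=\Side_m^\sharp$ with $m=25(4t)^2$, so that $n=O(t^6\log t)$. The protocols of
Proposition~\ref{prop:am} apply with a single row. Merlin's message then no longer
depends on the coins, so they are $\MA$ protocols.

Let $M$ be the acceptance matrix of a quantum protocol for $F$, with weight $K$. The
average of $\E_{\mu_x}M$ is at least $\frac78\cdot\frac23=\frac7{12}$ for
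$x\sim\nu_1$, and at most $\frac5{12}$ for $x\sim\nu_0$. The polynomial in
\eqref{eq:weight} has the same average under both, by Lemma~\ref{lem:side}. Thus
$2Kt^{-t}\ge1/6$, and $\mathsf Q^*(F)=\Omega(t\log t)=\Omega(n^{1/6})$.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{lem:interpolation}}\label{app}

Take the Lagrange coefficients
$\sigma_j:=\prod_{i\ne j}\omega_i/(\omega_i-\omega_j)$, where $i$ ranges over
$\{0,\dots,d\}$. They satisfy the interpolation identity, and the case $f=1$ gives
$\sum_j\sigma_j=1$. Therefore $\sum_j|\sigma_j|=1+2\delta$. Since $\omega_0$ is the
smallest node, $\sigma_0>0$. For $j\in[d]$,
\[
 |\sigma_j|=\frac1{25j^2-1}\prod_{i\in[d]\setminus\{j\}}\frac{i^2}{|i-j|\,(i+j)}
 =\frac1{25j^2-1}\cdot\frac{2\,(d!)^2}{(d-j)!\,(d+j)!}\le\frac1{12j^2}.
\]
The last step uses $\binom{2d}{d-j}\le\binom{2d}{d}$ and $25j^2-1\ge24j^2$. Hence
$\delta\le\sum_{j\ge1}|\sigma_j|\le\pi^2/72<1/6$. \qed

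\begin{thebibliography}{GGPR13}\small

\bibitem[AKKT20]{AKKT20} S.~Aaronson, R.~Kothari, W.~Kretschmer, J.~Thaler.
Quantum lower bounds for approximate counting via Laurent polynomials. CCC 2020.

\bibitem[AUY83]{AUY83} A.~Aho, J.~Ullman, M.~Yannakakis.
On notions of information transfer in VLSI circuits. STOC 1983.

\bibitem[ABB+16]{ABB16} A.~Anshu, A.~Belovs, S.~Ben-David, M.~G\"o\"os, R.~Jain,
R.~Kothari, T.~Lee, M.~Santha. Separations in communication complexity using cheat
sheets and information complexity. FOCS 2016.

\bibitem[BFS86]{BFS86} L.~Babai, P.~Frankl, J.~Simon.
Complexity classes in communication complexity theory. FOCS 1986.

\bibitem[BBC+01]{BBC01} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, R.~de Wolf.
Quantum lower bounds by polynomials. \emph{J.~ACM}, 2001.

\bibitem[BCGV16]{BCGV16} E.~Ben-Sasson, A.~Chiesa, A.~Gabizon, M.~Virza.
Quasi-linear size zero knowledge from linear-algebraic PCPs. TCC 2016.

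\bibitem[BBC+19]{BBC19} D.~Boneh, E.~Boyle, H.~Corrigan-Gibbs, N.~Gilboa, Y.~Ishai.
Zero-knowledge proofs on secret-shared data via fully linear PCPs. CRYPTO 2019.

\bibitem[BCH+17]{BCH17} A.~Bouland, L.~Chen, D.~Holden, J.~Thaler, P.~N.~Vasudevan.
On the power of statistical zero knowledge. FOCS 2017.

\bibitem[Gav26]{Gav26} D.~Gavinsky. Preprint, arXiv:2608.18784, 2026.

\bibitem[GGPR13]{GGPR13} R.~Gennaro, C.~Gentry, B.~Parno, M.~Raykova.
Quadratic span programs and succinct NIZKs without PCPs. EUROCRYPT 2013.

\bibitem[GH26]{GH26} M.~K.~Goh, H.~Hatami.
Communication complexity of point-line incidences over the reals. arXiv:2606.25192, 2026.

\bibitem[GHR25]{GHR25} M.~G\"o\"os, N.~Harms, A.~Riazanov.
Equality is far weaker than constant-cost communication. arXiv:2507.11162, 2025.

\bibitem[GLM+16]{GLM16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, D.~Zuckerman.
Rectangles are nonnegative juntas. \emph{SIAM J.~Comput.}, 2016.

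\bibitem[GPW18]{GPW18} M.~G\"o\"os, T.~Pitassi, T.~Watson.
The landscape of communication complexity classes. \emph{Comput.\ Complexity}, 2018.

\bibitem[GIM+16]{GIM16} V.~Goyal, Y.~Ishai, H.~Maji, A.~Sahai, A.~Sherstov.
Bounded-communication leakage resilience via parity-resilient circuits. FOCS 2016.

\bibitem[KPT97]{KPT97} J.~Kilian, E.~Petrank, G.~Tardos.
Probabilistically checkable proofs with zero knowledge. STOC 1997.

\bibitem[Kla03]{Kla03} H.~Klauck.
Rectangle size bounds and threshold covers in communication complexity. CCC 2003.

\bibitem[Kla07]{Kla07} H.~Klauck.
Lower bounds for quantum communication complexity. \emph{SIAM J.~Comput.}, 2007.

\bibitem[Kla11]{Kla11} H.~Klauck.
On Arthur Merlin games in communication complexity. CCC 2011.

\bibitem[LG26]{LG26} F.~Le Gall. Improved separations between quantum and classical
communication complexity of total functions. arXiv:2609.16726, 2026.

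\bibitem[LS09]{LS09} N.~Linial, A.~Shraibman. Lower bounds in communication complexity
based on factorization norms. \emph{Random Structures \& Algorithms}, 2009.

\bibitem[MP69]{MP69} M.~Minsky, S.~Papert. \emph{Perceptrons}. MIT Press, 1969.

\bibitem[She11]{She11} A.~Sherstov. The pattern matrix method. \emph{SIAM J.~Comput.}, 2011.

\bibitem[SS24]{SS24} A.~Sherstov, A.~Storozhenko.
The communication complexity of approximating matrix rank. FOCS 2024.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials
over finite fields. \emph{Math.\ Comp.}, 1990.

\bibitem[\v Spa08]{Spa08} R.~\v Spalek. A dual polynomial for OR. arXiv:0803.4516, 2008.

\bibitem[Ver95]{Ver95} N.~Vereshchagin. Lower bounds for perceptrons solving some
separation problems and oracle separation of AM from PP. ISTCS 1995.

\bibitem[WW26]{WW26} H.~Wang, P.~Wu. Efficient randomized communication without large
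monochromatic rectangles. arXiv:2609.20763, 2026.

\end{thebibliography}
\end{document}
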